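\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\bb{{\mathbf b}}
\newcommand\bc{{\mathbf c}}
\def\p{\partial}
\def\e{\varepsilon}
\def\ts{\tilde\sigma}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Maximal Steklov metrics on every compact surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the supremum of the first normalized Steklov eigenvalue is attained by a smooth metric on every compact connected surface with boundary, orientable or not. We also prove that the supremum increases strictly whenever a band is attached to the surface. The open case was that of a band joining two different boundary components. We settle it by proving conjectures of Karpukhin, Kusner, McGrath and Stern and of Petrides. The main new result is a rigidity property of free boundary minimal surfaces in the ball: the quadratic forms which are constant on the boundary have a common eigenvector.
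\end{abstract}
\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a compact connected Riemannian surface with nonempty boundary and outward unit normal $\nu$. A number $\sigma$ is a Steklov eigenvalue if some nonzero harmonic function $\phi$ satisfies $\p_\nu\phi=\sigma\phi$ on $\p\Sigma$. We list the eigenvalues with multiplicity as
$$0=\sigma_0(g)<\sigma_1(g)\le\sigma_2(g)\le\cdots$$
and put
$$\ts_k(g)=\sigma_k(g)L_g(\p\Sigma),\qquad M_k(\Sigma)=\sup_g\ts_k(g),$$
where $L_g$ is the length and $g$ runs over all smooth metrics. The number $M_1(\Sigma)$ is finite, see \cite{FS11,Med}. The basic question about it is whether it is attained. By Fraser and Schoen \cite{FS13,FS16}, a maximal metric comes from a branched free boundary minimal immersion of $\Sigma$ into a Euclidean ball by first eigenfunctions.

Weinstock \cite{W} showed that the round metric is maximal on the disk, where $M_1=2\pi$. Fraser and Schoen \cite{FS16} identified the maximal metrics on the annulus and on the M\"obius band. Fan, Tam and Yu \cite{FTY} computed the suprema of all $\ts_k$ among rotationally symmetric metrics on the annulus and decided which of them are attained.

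For the orientable surface $\Sigma_{\gamma,b}$ of genus $\gamma$ with $b$ boundary components, Petrides \cite{P19} proved that a maximal metric exists provided that
\begin{align}
M_1(\Sigma_{\gamma,b})&>M_1(\Sigma_{\gamma,b-1})&&\text{if }b\ge2,\label{gap1}\\
M_1(\Sigma_{\gamma,b})&>M_1(\Sigma_{\gamma-1,b+1})&&\text{if }\gamma\ge1.\label{gap2}
\end{align}
The arguments for such inequalities in \cite{FS16} and \cite{MP} turned out to have gaps, see \cite[Appendix A]{GL} and \cite[Section 1.3]{KKMS}. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} proved \eqref{gap1} and obtained existence in genus zero and one. They also showed that if \eqref{gap2} fails and $\Sigma_{\gamma-1,b+1}$ has a maximal metric, then any two points on different boundary components are identified by some map into a ball by first eigenfunctions which takes the boundary to the sphere. They conjectured that this never happens. Petrides \cite{P24} reduced the problem further to the same conjecture for conformal maps. The corresponding existence problem for the Laplacian on closed surfaces was solved in \cite{P24,KPS}, by letting the two ends of a handle approach each other. This is impossible for a band joining two boundary components, and \eqref{gap2} is singled out in \cite{KPS} as the remaining open problem.

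In this paper we solve the existence problem for all surfaces. We have the following:

\begin{thm}\label{thm-exist}
On every compact connected surface $\Sigma$ with nonempty boundary, orientable or not, there is a smooth metric $g$ with $\ts_1(g)=M_1(\Sigma)$.
\end{thm}

We say that $\Sigma'$ is obtained from $\Sigma$ by \emph{attaching a band} if it is obtained by gluing two opposite sides of a rectangle to two disjoint arcs of $\p\Sigma$. The arcs may lie on any components, and the band may be twisted.

\begin{thm}\label{thm-band}
Let $\Sigma'$ be obtained from $\Sigma$ by attaching a band. Then $\ts_k(g)<M_k(\Sigma')$ for every metric $g$ on $\Sigma$ and every $k\ge1$.
\end{thm}

The two theorems give $M_1(\Sigma)<M_1(\Sigma')$, so \eqref{gap2} always holds. Theorem \ref{thm-exist} does not extend to $k=2$, since $M_2$ is not attained on the disk \cite{GP}. The conjecture of \cite{FTY} that $M_2$ is never attained is not addressed here.

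Both theorems rest on the next one. An \emph{eigenmap} for an eigenvalue $\sigma>0$ is a map $u:\Sigma\to\R^m$, for some $m$, whose components lie in the eigenspace of $\sigma$ and which satisfies $|u|=1$ on $\p\Sigma$. It is \emph{conformal} if the pull-back of the Euclidean metric is a pointwise multiple of $g$. A conformal eigenmap is a branched free boundary minimal immersion into the unit ball.

\begin{thm}\label{thm-sep}
Suppose that $\p\Sigma$ is disconnected, and let $\sigma>0$ be a Steklov eigenvalue of a metric $g$ on $\Sigma$.
\begin{itemize}
\item[(i)] There are points $p,q$ on different components of $\p\Sigma$ such that $u(p)\ne u(q)$ for every conformal eigenmap $u$ for $\sigma$.
\item[(ii)] If $\ts_1(g)=M_1(\Sigma)$ and $\sigma=\sigma_1(g)$, then $p,q$ can be chosen so that $u(p)\neq u(q)$ for every eigenmap $u$ for $\sigma$.
\end{itemize}
\end{thm}

Part (i) contains the conjecture of \cite{P24}, and part (ii) is the conjecture of \cite{KKMS}. The difficulty is that the eigenspace may be large, so that a different eigenmap could serve for each pair $(p,q)$. If $u$ and $Bu$ are both eigenmaps, with $B$ linear, then the quadratic form of $B^TB$ is constant on $u(\p\Sigma)$. We show in Theorem \ref{thm-quadric} that the quadratic forms with this property have a common eigenvector. For this we reflect repeatedly in two boundary curves. This gives a vector space of dimension two over a field of Laurent series, and each of the quadratic forms acts on it. The resulting operators are $2\times2$ matrices and, apart from a degenerate case, also scalar pseudo-differential operators. This forces them to commute.

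Continuing a minimal surface across a free boundary by ordinary differential equations is an idea of Lewy \cite{Lewy}. Our use of commuting operators and of their common eigenfunctions is in the tradition of Schur \cite{Schur} and Burchnall and Chaundy \cite{BC}. The principle that a statement like Theorem \ref{thm-sep} implies a strict inequality is due to \cite{KKMS,P24}. We give a short direct proof of it in Section \ref{sec-band}, valid for all metrics and all $k$. Theorem \ref{thm-exist} is proved in Section \ref{sec-exist}.

\section{Analytic continuation of eigenmaps}\label{sec-cont}

In this section and the next, $\p\Sigma$ is disconnected and $g$ is scaled so that the eigenvalue under consideration is $1$. An eigenmap $u:\Sigma\to\R^m$ is \emph{full} if its components are linearly independent. Every eigenmap becomes full when $\R^m$ is replaced by the linear span of its image. For a full eigenmap, let $W(u)$ be the space of real symmetric $m\times m$ matrices $A$ such that $Au\cdot u$ is constant on $\p\Sigma$, and denote this constant by $\ell(A)$. Then $I\in W(u)$ and $\ell(I)=1$. The dot product is extended to $\C^m$ \emph{bilinearly}.

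Let $X$ be the universal cover of $\Sigma$, with a chosen orientation and the complex structure given by $g$. The components of $\p X$ are lines. We write $s$ for arc length on them, increasing in the direction of the boundary orientation, and a prime for $d/ds$. Holomorphic functions on $X$ are understood to be smooth up to $\p X$. They satisfy $F'=i\p_\nu F$ there.

We will use three standard facts. A holomorphic function vanishing on a boundary arc is zero. A harmonic function with zero Cauchy data on a boundary arc is zero. A linear system of ordinary differential equations with holomorphic coefficients has a unique holomorphic solution on $X$ with a given value at a given point, which may lie on $\p X$.

Lift the full eigenmap $u$ to $X$, and let $f:X\to\C^m$ be holomorphic with real part $u$. Since $\p_\nu u=u$,
\begin{equation}\label{eq-f}
f'=u'+iu\quad\text{on }\p X.
\end{equation}
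If $a\in\C^m$ and $a\cdot df=0$, then $\bar a\cdot u=\frac12\bar a\cdot f+\text{const}$. Thus
\begin{equation}\label{eq-hol}
a\cdot df=0\ \Longrightarrow\ F=\bar a\cdot u\text{ is holomorphic and }F'=iF\text{ on }\p X.
\end{equation}

\begin{lem}\label{lem-cont}
For each component $\Gamma$ of $\p X$, there is a holomorphic solution $(b_\Gamma,\psi_\Gamma):X\to\C\times\C^m$ of
\begin{equation}\label{eq-sys}
d\psi=b\,df,\qquad db=\psi\cdot df
\end{equation}
which equals $e^{is}(1,u)$ on $\Gamma$. Moreover, $u|_{\p\Sigma}$ is real analytic in conformal boundary charts.
\end{lem}

\begin{proof}
By \eqref{eq-f} and $|u|=1$, the pair $e^{is}(1,u)$ solves \eqref{eq-sys} along $\Gamma$. So it agrees on $\Gamma$ with the holomorphic solution which has the same value at one point. The map $\psi_\Gamma/b_\Gamma$ is holomorphic near $\Gamma$ and equals the real map $u$ on $\Gamma$. The last statement follows by Schwarz reflection.
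\end{proof}

\begin{defn}
The metric $g$ is \emph{exceptional} if there is a nonzero holomorphic function $b$ on $X$ with $b'=ib$ on all of $\p X$.
\end{defn}

We first deal with exceptional metrics, under the following hypothesis on $u$:
\begin{equation}\tag{H}
\text{$u$ is conformal, or $\sigma_1(g)=1$ and some eigenmap is conformal.}
\end{equation}

\begin{lem}\label{lem-exc}
If $g$ is exceptional and the full eigenmap $u$ satisfies {\rm(H)}, then $W(u)=\R I$.
\end{lem}

\begin{proof}
Let $b$ be as in the definition. Then $|b|$ is a positive constant on each component of $\p X$.

\emph{Step 1: for any full eigenmap $u$, there is a holomorphic $\psi$ with $\psi=bu$ on $\p X$.} Each $b_\Gamma$ is a multiple of $b$. Rescale $(b_\Gamma,\psi_\Gamma)$ so that $b_\Gamma=b$. Then $\psi_\Gamma=bu$ on $\Gamma$, and hence $\psi_\Gamma\cdot\psi_\Gamma=b^2$ on $X$. For two components $\Gamma,\Gamma^*$, equations \eqref{eq-sys} show that $a=\psi_\Gamma-\psi_{\Gamma^*}$ is constant and that $a\cdot df=0$. By \eqref{eq-hol}, $\bar a\cdot u=\kappa b$ for some $\kappa\in\C$. The function $a\cdot\psi_\Gamma$ is constant, and on $\Gamma$ it equals $\bar\kappa|b|^2$. The same holds for $\Gamma^*$. Therefore
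$$0=a\cdot(\psi_\Gamma+\psi_{\Gamma^*})=\bar\kappa\left(|b|^2\big|_\Gamma+|b|^2\big|_{\Gamma^*}\right).$$
So $\kappa=0$, and $a=0$ because $u$ is full.

\emph{Step 2: if $u$ is conformal, then $m=2$.} In this case $|u'|=|\p_\nu u|=1$, so $m\ge2$. Let $\hat\Sigma$ be the quotient of $X$ by the orientation preserving deck transformations, and let $\hat L$ be its boundary length. The meromorphic map $U=\psi/b$ and the meromorphic form $db/b$ restrict to $u$ and $i\,ds$ on $\p X$, so they descend to $\hat\Sigma$. By the residue theorem $\hat L=2\pi d$, where $d$ is the number of zeros of $b$ on $\hat\Sigma$, with multiplicity.

For a unit vector $a\in\R^m$, the function $a\cdot U$ extends by reflection to a nonzero meromorphic function on the double of $\hat\Sigma$. It has at most $2d$ poles, and so at most $2d$ zeros. By Crofton's formula on the sphere, the average over $a$ of the number of zeros of $a\cdot u$ on $\p\hat\Sigma$ is $\hat L/\pi=2d$. Hence $a\cdot U$ has no interior zero for almost every $a$. If $m\ge3$, take an interior point $x$ with $b(x)\ne0$ and a unit vector $a$ orthogonal to the real and imaginary parts of $U(x)$. Then $a\cdot U$ has an interior zero, and by Rouch\'e's theorem the same is true for all nearby $a$. This is a contradiction. So $m=2$, the set $u(\p\Sigma)$ is the whole unit circle, and $W(u)=\R I$.

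\emph{Step 3.} Suppose now that $\sigma_1(g)=1$ and that $v$ is a full conformal eigenmap. By Step 2, $v$ maps into $\R^2=\C$ and runs along the unit circle with unit speed. After conjugating $v$ and rescaling $b$ if necessary, $v=b$ on one component of $\p X$. Then $v-b$ has zero Cauchy data there, so $v=b$ on $X$. In particular all deck transformations preserve the orientation.

Let $\phi$ be a real linear combination of the components of $u$ and $v$ with $\int_{\p\Sigma}\phi v=0$. By Step 1 there is a holomorphic $F$ with $F=b\phi$ on $\p X$, and it descends to $\Sigma$. We have $\int_{\p\Sigma}F=0$ and
$$\int_\Sigma|\nabla F|^2=\operatorname{Re}\int_{\p\Sigma}-iF'\bar F=\int_{\p\Sigma}|F|^2.$$
Since $\sigma_1(g)=1$, it follows that $\p_\nu F=F$, that is, $F'=iF$. So $F$ is a multiple of $b$, and $\phi$ is constant. Hence $\phi=0$. This shows that $u=Bv$ for a linear map $B$. As $|u|=1$ on $\p\Sigma$, the map $B$ is isometric. So $u$ is conformal and Step 2 applies.
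\end{proof}

\section{Quadrics containing the boundary}\label{sec-quad}

Let $u$ be a full eigenmap and write $W=W(u)$. Until Theorem \ref{thm-quadric} we assume that $g$ is not exceptional. Fix a component $\Gamma_0$ of $\p X$. The function $b_{\Gamma_0}$ fails to satisfy $b'=ib$ on some other component $\Gamma_1$. Hence
\begin{equation}\label{eq-nonexc}
\text{no nonzero holomorphic function satisfies $b'=ib$ on $\Gamma_0\cup\Gamma_1$.}
\end{equation}
By \eqref{eq-hol}, the components of $df$ are then linearly independent over $\C$.

For $j\in\Z$ put $\e_j=(-1)^j$ and $J_j=\frac{d}{ds}-i\e_j$. For even $j$, let $\Gamma_j=\Gamma_0$, $f_j=f$, and let $\cO_j$ be the space of holomorphic functions on $X$. For odd $j$, let $\Gamma_j=\Gamma_1$, $f_j=\bar f$, and let $\cO_j$ be the space of antiholomorphic functions. Then $f_j'=u'+i\e_ju$ on $\p X$. One can picture a row of copies of $X$, in which copy $j$ is the mirror image of copy $j-1$ in $\Gamma_j$.

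\begin{defn}
A \emph{chain} is a sequence $\bb=(b_j)_{j\in\Z}$ with $b_j\in\cO_j$, such that $b_j=0$ for all sufficiently negative $j$ and
\begin{equation}\label{eq-chain}
J_jb_j=J_{j-1}b_{j-1}\quad\text{on }\Gamma_j
\end{equation}
for all $j$. Let $\cC$ be the space of chains, and let $\cC_n$ be the subspace of those with $b_j=0$ for $j<n$. A chain is \emph{finite} if only finitely many $b_j$ are nonzero.
\end{defn}

We want each $A\in W$ to act on $\cC$. Consider the following system for a triple $(b,\psi,c)$ with values in $\C\times\C^m\times\C$:
\begin{equation}\tag{$S_j$}
d\psi=b\,df_j,\qquad dc=A\psi\cdot df_j-\ell(A)\,db.
\end{equation}

\begin{lem}\label{lem-reflect}
Let $(b,\psi,c)$ solve $(S_{j-1})$ along $\Gamma_j$, and let $J_j\tilde b=J_{j-1}b$ on $\Gamma_j$. Put
$$y=\psi-bu,\qquad\tilde\psi=y+\tilde bu,\qquad\tilde c=2Ay\cdot u-c.$$
Then $(\tilde b,\tilde\psi,\tilde c)$ solves $(S_j)$ along $\Gamma_j$, and $J_j\tilde c=J_{j-1}c$.
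\end{lem}

\begin{proof}
Write $\e=\e_{j-1}$. The first equation of $(S_{j-1})$ is equivalent to
\begin{equation}\label{eq-y}
y'=-(J_{j-1}b)\,u.
\end{equation}
In the same way, the first equation of $(S_j)$ is equivalent to $y'=-(J_j\tilde b)u$, so it holds. Let $w=Ay\cdot u$. Since $Au\cdot u=\ell(A)$ and $Au\cdot u'=0$, we have $w'=Ay\cdot u'-\ell(A)J_{j-1}b$ and
$$c'=A(y+bu)\cdot(u'+i\e u)-\ell(A)b'=w'+i\e w.$$
By the same computation, the second equation of $(S_j)$ reads $\tilde c'=w'-i\e w$. It holds because $\tilde c=2w-c$. Finally, $J_j\tilde c=w'-i\e w+i\e(2w-c)=c'-i\e c$.
\end{proof}

Given a chain $\bb$, we define $\psi_j\in\cO_j^m$ and $c_j\in\cO_j$ recursively. They are zero for very negative $j$. The triple $(b_j,\psi_j,c_j)$ solves $(S_j)$ on $X$, and the constants of integration are fixed by
\begin{equation}\label{eq-match}
\psi_j-b_ju=\psi_{j-1}-b_{j-1}u=:y_j,\qquad c_j+c_{j-1}=2Ay_j\cdot u\qquad\text{on }\Gamma_j.
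\end{equation}
By Lemma \ref{lem-reflect}, these conditions hold along $\Gamma_j$ once they hold at one point, and $(c_j)$ is again a chain. We denote it by $T_A\bb$. The $\psi_j$ do not depend on $A$. If $\bb\in\cC_n$, then $y_n=0$ and $c_{n-1}=0$, so $c_n$ vanishes on $\Gamma_n$ and hence on $X$. Thus
\begin{equation}\label{eq-raise}
T_A\,\cC_n\subset\cC_{n+1}.
\end{equation}

Let $\tau$ be the shift $(\tau\bb)_j=b_{j-2}$. A formal Laurent series in $\tau$ acts on chains, because each entry of the result is a finite sum. So $\cC$ is a vector space over the field $\C((\tau))$, and $T_A$ is linear over this field.

\begin{lem}\label{lem-dim}
For every $n$, $\dim_\C\cC_n/\cC_{n+1}=1$. Hence $\cC$ has dimension two over $\C((\tau))$.
\end{lem}

\begin{proof}
We prove the following by induction on $N\ge0$. Suppose that $b_j\in\cO_j$ are given for $j<k$, satisfy \eqref{eq-chain} for $j<k$, and vanish for $j<k-N$. Then every solution $\tilde b$ of $J_k\tilde b=J_{k-1}b_{k-1}$ on $\Gamma_k$ is the restriction of a function in $\cO_k$.

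Take $A=I$. Define $\psi_j,c_j$ for $j<k$ as above, and define $\tilde\psi,\tilde c$ on $\Gamma_k$ as in Lemma \ref{lem-reflect}. If $N=0$, then $\tilde c=0$. If $N\ge1$, then $c_j=0$ for $j<k-N+1$, as in \eqref{eq-raise}, and the induction hypothesis applies to the $c_j$ and $\tilde c$. In both cases $\tilde c$ is the restriction of some $c_k\in\cO_k$. Along $\Gamma_k$, the pair $(\tilde b,\tilde\psi)$ solves the linear system
$$d\psi=b\,df_k,\qquad db=\psi\cdot df_k-dc_k.$$
Its coefficients are holomorphic on $X$ for even $k$ and antiholomorphic for odd $k$. So $\tilde b$ extends as claimed.

For $\bb\in\cC_n$, the entry $b_n$ is a multiple of $e^{i\e_ns}$ on $\Gamma_n$. By what we have just proved, every multiple occurs. This gives the first statement. It follows that a chain in $\cC_0\setminus\cC_1$ and a chain in $\cC_1\setminus\cC_2$ form a basis over $\C((\tau))$.
\end{proof}

\begin{lem}\label{lem-inj}
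For every $\lambda\in\C$, the operator $T_I-\lambda$ is injective on $\cC$.
\end{lem}

\begin{proof}
For $\lambda\ne0$ this follows from \eqref{eq-raise}. Suppose that $T_I\bb=0$ with $\bb\in\cC_n\setminus\cC_{n+1}$. Then $y_j\cdot u=0$ on $\Gamma_j$ and $db_j=\psi_j\cdot df_j$ for all $j$. Since $\bar f_{n+1}=f_n$, differentiation shows that
$$P=\psi_n\cdot\bar\psi_{n+1}-b_n\bar b_{n+1}$$
is constant on $X$. On $\Gamma_{n+1}$ we have $P=|y_{n+1}|^2$. On $\Gamma_n=\Gamma_{n+2}$ we have $\psi_n=b_nu$, so $P=b_n\,u\cdot\bar y_{n+2}=0$. Hence $y_{n+1}=0$, and \eqref{eq-y} gives $J_nb_n=0$ on $\Gamma_{n+1}$. Also $J_nb_n=0$ on $\Gamma_n$. So $b_n$ or $\bar b_n$ contradicts \eqref{eq-nonexc}.
\end{proof}

We now look for a vector $a$ such that
\begin{equation}\label{eq-goal}
a\in\C^m\setminus\{0\}\quad\text{and}\quad Aa\in\C a\ \text{ for all }A\in W.
\end{equation}
Since the components of $df$ are independent, it is enough to show that each $Aa\cdot df$ is a constant multiple of $a\cdot df$.

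\begin{lem}\label{lem-finite}
If there is a nonzero finite chain, then \eqref{eq-goal} holds for some $a$.
\end{lem}

\begin{proof}
Let $\bb\ne0$ be a chain supported in $[n,n+k]$, with $k$ as small as possible among all nonzero finite chains. By $(S_j)$ and \eqref{eq-match}, the $\psi_j$ with $j>n+k$ are all equal to one constant vector $a$.

Let $\bc=T_A\bb$ and $e_j=c_j-Aa\cdot f_j$. For $j>n+k$ we have $de_j=0$, and $e_j+e_{j-1}=0$ on $\Gamma_j$ by \eqref{eq-match}. So $e_{n+k}$ is constant as well, and there is $\kappa_A\in\C$ with
\begin{equation}\label{eq-tail}
c_j=Aa\cdot f_j+\e_j\kappa_A\quad\text{for all }j\ge n+k.
\end{equation}
Together with \eqref{eq-raise}, this shows that $(1-\tau)T_A\bb$ is supported in $[n+1,n+k+1]$. By Lemma \ref{lem-dim} and the minimality of $k$, any two chains supported in this interval are linearly dependent over $\C$. Since $T_I\bb\neq0$, each $T_A\bb$ is a complex multiple of $T_I\bb$. If $a\ne0$, then \eqref{eq-goal} follows by differentiating \eqref{eq-tail}.

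Suppose that $a=0$, and let $\bc=T_I\bb\in\cC_{n+1}$. Then $c_j=\e_j\kappa$ for $j\ge n+k$, and $\kappa\ne0$ by minimality. The chain $\bb^*=(1-\tau)\bc$ is nonzero and supported in $[n+1,n+k+1]$. So $c_{n+1}=b^*_{n+1}\ne0$, again by minimality. Apply the above argument to $\bb^*$. If its vector $a^*$ is nonzero, we are done. Otherwise $\bc^*=T_I\bb^*\in\cC_{n+2}$ satisfies $c_j^*=\e_j\kappa^*$ for $j\ge n+k+1$, with $\kappa^*\ne0$. Then $\kappa^*\bc-\kappa\bc^*$ has a nonzero entry at $n+1$ and is supported in $[n+1,n+k]$. This contradicts the choice of $k$.
\end{proof}

Suppose now that there is no nonzero finite chain. Then
\begin{equation}\label{eq-inf}
\text{the entries $b_{2j}$ of a nonzero chain span an infinite dimensional space.}
\end{equation}
Indeed, let $\bb\in\cC_n\setminus\cC_{n+1}$, and suppose that $\sum_{2j\ge n}\lambda_jb_{2j}=0$ is a nontrivial finite relation. The chain $\sum\lambda_j\tau^{-j}\bb$ does not lie in $\cC_1$, and its entry at $0$ vanishes. Replacing its entries of positive index by zero gives a nonzero finite chain.

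Put $R_A=T_A+\ell(A)$. By $(S_j)$,
\begin{equation}\label{eq-R}
d(R_A\bb)_j=A\psi_j\cdot df_j,\qquad d\psi_j=b_j\,df_j.
\end{equation}

\begin{lem}\label{lem-comm}
If there is no nonzero finite chain, then $R_AR_B=R_BR_A$ for all $A,B\in W$.
\end{lem}

\begin{proof}
Fix an interior point $x_0\in X$ and a holomorphic coordinate $x$ near it, and write $\p=d/dx$. Let $\cM$ be the field of meromorphic germs at $x_0$. The ring $\cM[\p]$ of differential operators lies in the skew field $\cM((\p^{-1}))$ of formal pseudo-differential operators. We need two classical facts. First, two nonzero differential operators have a nonzero common left multiple. Second, the centralizer of a pseudo-differential operator $L$ of order $n\ne0$ is commutative \cite{Schur}. (After adjoining a root of its leading coefficient to $\cM$, $L$ has a root $L^{1/n}$ of order one. Comparing leading coefficients repeatedly shows that any operator commuting with $L$ is a Laurent series in $L^{-1/n}$ with constant coefficients.)

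Say that a $\C$-linear map $\Lambda:\cC\to\cM$ is \emph{represented} by $P\in\cM((\p^{-1}))$ if there is a nonzero $D\in\cM[\p]$ such that $DP\in\cM[\p]$ and
$$D(\Lambda\bb)=(DP)\,b_0\quad\text{for all }\bb\in\cC.$$
The map $\bb\mapsto b_0$ is represented by $1$. Sums are represented by sums, by the first fact. Suppose that $\Lambda$ is represented by $P$. For $0\neq\varphi\in\cM$, the map $\varphi\Lambda$ is represented by $\varphi P$, using $D\varphi^{-1}$. Any linear map $\tilde\Lambda$ with $\p\circ\tilde\Lambda=\Lambda$ is represented by $\p^{-1}P$, using $D\p$.

Let $\varphi_1,\dots,\varphi_m$ be the components of $df/dx$, and put
$$P_A=\sum_{i,l}A_{il}\,\p^{-1}\varphi_i\,\p^{-1}\varphi_l.$$
Let $\Pi$ be a complex polynomial in two noncommuting variables. By \eqref{eq-R} and induction on the degree, the map $\bb\mapsto(\Pi(R_A,R_B)\bb)_0$ is represented by $\Pi(P_A,P_B)$, using some $D$. We claim that
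\begin{equation}\label{eq-iso}
\Pi(R_A,R_B)=0\iff\Pi(P_A,P_B)=0.
\end{equation}
If the left side holds, the differential operator $D\,\Pi(P_A,P_B)$ annihilates $b_0$ for all chains $\bb$. By shifting, it annihilates all even entries of all chains, so it is zero by \eqref{eq-inf}. If the right side holds, then $D$ annihilates all even entries of all chains in the image of $\Pi(R_A,R_B)$. So this image is zero by \eqref{eq-inf}. This proves \eqref{eq-iso}.

By Lemma \ref{lem-dim}, $[R_A,R_B]$ is a $2\times2$ matrix over $\C((\tau))$ with trace zero. Its square is a scalar, and so commutes with $R_A$ and $R_B$. By \eqref{eq-iso}, $L=[P_A,P_B]^2$ commutes with $P_A$ and $P_B$. If $[P_A,P_B]\ne0$, then $L$ is nonzero and has negative order, which contradicts the second fact. So $[P_A,P_B]=0$, and $[R_A,R_B]=0$ by \eqref{eq-iso}.
\end{proof}

\begin{lem}\label{lem-infinite}
If there is no nonzero finite chain, then \eqref{eq-goal} holds for some $a$.
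\end{lem}

\begin{proof}
Let $\F=\C((t))$ with $t^2=\tau$. Every element of $\C((\tau))$ has a square root in $\F$. So the commuting $2\times2$ matrices $R_A$ have a common eigenvector $\mathbf v\in\cC\otimes_{\C((\tau))}\F$, with eigenvalues $r(A)\in\F$. Put $r=r(I)$. By Lemma \ref{lem-inj}, $r\notin\C$. Hence $z=1/r$ is transcendental over $\C$.

To a chain we associate the formal series
$$b=\sum b_{2j}\tau^j,\quad\psi=\sum\psi_{2j}\tau^j,\quad\tilde b=\sum b_{2j+1}\tau^j,\quad\tilde\psi=\sum\psi_{2j+1}\tau^j.$$
They depend $\C((\tau))$-linearly on the chain. Extend them $\F$-linearly, and from now on let these letters denote the series of $\mathbf v$. They are Laurent series in $t$ whose coefficients are functions on $X$. Separating even and odd powers of $t$, we see from \eqref{eq-inf} that $b\ne0$. By \eqref{eq-R},
\begin{equation}\label{eq-eig}
d\psi=b\,df,\qquad A\psi\cdot df=r(A)\,db\quad\text{for all }A\in W,
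\end{equation}
and the same holds for $(\tilde b,\tilde\psi)$ with $\bar f$ in place of $f$. Therefore
$$\kappa=\psi\cdot\psi-rb^2\quad\text{and}\quad\tilde\kappa=\tilde\psi\cdot\tilde\psi-r\tilde b^2$$
are constants in $\F$. On $\Gamma_1$, conditions \eqref{eq-match} with $A=I$ read
$$\psi-bu=\tilde\psi-\tilde bu=:y,\qquad(r-1)(b+\tilde b)=2y\cdot u.$$
They give $\kappa=y\cdot y+(r-1)b\tilde b=\tilde\kappa$. On $\Gamma_0$ the same conditions hold with $(\tau\tilde b,\tau\tilde\psi)$ in place of $(\tilde b,\tilde\psi)$, and they give $\kappa=\tau^2\tilde\kappa$. Hence $\kappa=0$.

We now specialize $z$ to $0$. For any solution of $d\psi=b\,df$, $db=z\,\psi\cdot df$, repeated differentiation gives
$$\p^n(A\psi\cdot\p f)(x_0)=p_{A,n}\big(z,b(x_0),\psi(x_0)\big),$$
where $p_{A,n}(z,\beta,a)$ is a polynomial with complex coefficients which is linear in $(\beta,a)$. By \eqref{eq-eig} and $\kappa=0$, the point $(z,\beta,a)=(z,b(x_0),\psi(x_0))\in\F^{m+2}$ satisfies
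\begin{equation}\label{eq-alg}
\beta^2=z\,a\cdot a,\qquad p_{A,n}\,p_{I,l}=p_{A,l}\,p_{I,n}\qquad(A\in W,\ n,l\ge0).
\end{equation}
Here $(\beta,a)\ne0$, since otherwise all derivatives of $b$ would vanish at $x_0$.

By Chevalley's extension theorem \cite[Theorem 5.21]{AM}, the homomorphism $\C[z]\to\C$ with $z\mapsto0$ extends to a homomorphism $\mathcal V\to\C$, where $\mathcal V$ is a valuation ring of $\F$. Equations \eqref{eq-alg} are homogeneous in $(\beta,a)$. After dividing $(\beta,a)$ by one of its coordinates, we may assume that all coordinates lie in $\mathcal V$ and that one of them is $1$. Applying the homomorphism, we get a complex solution of \eqref{eq-alg} with $z=0$ and $(\beta,a)\ne0$.

The first equation gives $\beta=0$, so $a\ne0$. For $z=0$, the solution with initial value $(0,a)$ is $b\equiv0$, $\psi\equiv a$. So the remaining equations say that the Taylor series of $Aa\cdot\p f$ and $a\cdot\p f$ are proportional. Since $a\cdot\p f\not\equiv0$, this gives \eqref{eq-goal}.
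\end{proof}

We now drop the assumption that $g$ is not exceptional.

\begin{thm}\label{thm-quadric}
Let $\p\Sigma$ be disconnected, and let $u:\Sigma\to\R^m$ be a full eigenmap satisfying {\rm(H)}. Then the matrices in $W(u)$ have a common eigenvector in $\R^m$.
\end{thm}

\begin{proof}
If $g$ is exceptional, use Lemma \ref{lem-exc}. Otherwise Lemmas \ref{lem-finite} and \ref{lem-infinite} give a common eigenvector $a\in\C^m$. The eigenvalues are real because the matrices are real and symmetric. So the real or the imaginary part of $a$ is a common eigenvector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sep}]
Scale $g$ so that $\sigma=1$, and let $E$ be the eigenspace. Let $\cK$ be the class of conformal eigenmaps in case (i), and the class of all eigenmaps in case (ii). A metric which maximizes $\ts_1$ has a conformal eigenmap for $\sigma_1$ by \cite[Proposition 2.4]{FS13}. So (H) holds for all members of $\cK$ in both cases. For $u\in\cK$, let $E(u)\subset E$ be the span of its components.

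Let $\Phi:\Sigma\to\R^N$ be given by an $L^2(\p\Sigma)$-orthonormal basis of $E$. Up to a linear isometry, every eigenmap has the form $B\Phi$, where $B$ is an $N\times N$ matrix with $\operatorname{tr}B^TB=L_g(\p\Sigma)$. In this sense $\cK$ is compact.

Fix a component $C$ of $\p\Sigma$. An element of $E$ which vanishes on $C$ has zero Cauchy data there. So the elements of $E$ which are constant on $C$ form a space of dimension at most one. No nonzero element of $E$ is constant on $\p\Sigma$. Hence there is a component $C^*\ne C$ such that no nonzero element of $E$ is constant on $C\cup C^*$.

Suppose that the theorem is false. Choose a subspace $V\subset E$ of least dimension with the following property: for every $(p,q)\in C\times C^*$, there is $v\in\cK$ with $E(v)\subset V$ and $v(p)=v(q)$. By minimality, $V=E(v_1)+\dots+E(v_n)$ for some $v_1,\dots,v_n\in\cK$. The map $n^{-1/2}(v_1,\dots,v_n)$ belongs to $\cK$. So there is a full $u\in\cK$ with $E(u)=V$. Let $a$ be a real common eigenvector of $W(u)$. By Lemma \ref{lem-cont} and the choice of $C^*$, the function $a\cdot(u(p)-u(q))$ is real analytic and not identically zero on $C\times C^*$. So it is nonzero on a dense set.

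Take $(p,q)$ in this set and a corresponding $v$. Then $v=Bu$ for a linear map $B$, and $B^TB\in W(u)$. Write $B^TBa=\lambda a$. Then
$$0=Ba\cdot(v(p)-v(q))=\lambda\,a\cdot(u(p)-u(q)).$$
So $\lambda=0$ and $Ba=0$. This means that $E(v)$ lies in the proper subspace $V^*=\{e\cdot u:e\perp a\}$ of $V$. Since $\cK$ is compact, $V^*$ has the above property for all $(p,q)\in C\times C^*$. This contradicts the choice of $V$.
\end{proof}

\section{Steklov eigenvalues after attaching a band}\label{sec-band}

In this section $\p\Sigma$ may be connected. Let $g$ be any metric, scaled so that $\sigma_k(g)=1$. Let $E$ be the eigenspace of this eigenvalue, to which all eigenmaps below refer. We write $\cE$ for the Dirichlet integral, which is conformally invariant.

Let $S$ be a smooth symmetric trace free endomorphism of $T\Sigma$ with compact support in the interior, and let $\varphi\in C^\infty(\p\Sigma)$ have integral zero. Put
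$$N_{S,\varphi}(\phi)=\int_\Sigma\langle S\nabla\phi,\nabla\phi\rangle-\int_{\p\Sigma}\varphi\phi^2.$$
The next lemma is a variant of the separation argument of Nadirashvili \cite{N} and of Fraser and Schoen \cite{FS13}.

\begin{lem}\label{lem-HB}
Let $p,q\in\p\Sigma$ be such that $u(p)\ne u(q)$ for every conformal eigenmap $u$. Then there are $S$ and $\varphi$ such that the form $N_{S,\varphi}(\phi)+(\phi(p)-\phi(q))^2$ is positive definite on $E$.
\end{lem}

\begin{proof}
As $S$ and $\varphi$ vary, these forms fill an affine subspace of the space of quadratic forms on $E$. Suppose that it misses the open cone of positive definite forms. Then some nonzero linear functional is nonnegative on the cone and nonpositive on the affine subspace. Such a functional has the form $Q\mapsto\sum Q(u_i)$ with $u_i\in E$ not all zero. Let $u=(u_i)$. Then $u(p)=u(q)$, and $\sum N_{S,\varphi}(u_i)=0$ for all $S$ and $\varphi$. The latter says that $u$ is conformal and that $|u|$ is constant on $\p\Sigma$. So a multiple of $u$ is a conformal eigenmap, which is a contradiction.
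\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-band}]
We first choose distinct points $p,q$ as in Lemma \ref{lem-HB}. If the ends of the band lie on different components, we use Theorem \ref{thm-sep}(i). If they lie on the same component, we take $p$ and $q$ close together on one component. This works because conformal eigenmaps satisfy $|u'|=1$, while $|u''|$ is bounded independently of $u$, since $E$ has finite dimension and $\int_{\p\Sigma}|u|^2=L_g(\p\Sigma)$. By the classification of surfaces, attaching a band at $p$ and $q$ with a suitable twist gives a surface diffeomorphic to $\Sigma'$. Let $N=N_{S,\varphi}$ be given by the lemma.

For small $\delta>0$ let $g_\delta=g(e^{-\delta S}\cdot,\cdot)$ and $\rho_\delta=1+\delta\varphi$. The Dirichlet integral of $g_\delta$ is $\int_\Sigma\langle e^{\delta S}\nabla\phi,\nabla\phi\rangle$, and $g_\delta=g$ near $\p\Sigma$. Fix conformal charts which map neighborhoods of $p$ and $q$ to upper half disks centered at $0$, with coordinate $x$ along the boundary. Glue the short sides of a Euclidean rectangle of width $2\delta^2$ and length $\delta$ to the two intervals $|x|\le\delta^2$. Near each end, the result is a plane region with two reentrant corners. Round off each corner by adding a piece within distance $\delta^2$ of it. We get a smooth surface $\Sigma_\delta\cong\Sigma'$ with a smooth conformal structure. It contains $(\Sigma,g_\delta)$ and the rectangle, and its boundary contains $\p\Sigma$ outside the two intervals $|x|\le2\delta^2$.

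Let $H\subset H^1(\Sigma)$ consist of the functions which are orthogonal in $L^2(\p\Sigma)$ to all eigenfunctions with eigenvalue less than $1$. It has codimension at most $k$. Write $\phi\in H$ as $e+w$, with $e\in E$ and $w$ orthogonal to $E$ in $L^2(\p\Sigma)$. Then
$$\cE_g(\phi)-\int_{\p\Sigma}\phi^2=\cE_g(w)-\int_{\p\Sigma}w^2\ge c\|w\|^2.$$
Here $\|\cdot\|$ is the $H^1(\Sigma)$ norm, and $c,c_1,C$ denote positive constants independent of $\delta$.

Let $d_\delta(\phi)$ be the difference of the mean values of $\phi$, with respect to $dx$, over the two intervals $|x|\le\delta^2$. By the Cauchy--Schwarz inequality, the Dirichlet integral of a function over the rectangle is at least $2\delta\,d_\delta(\phi)^2$. The trace embedding $H^1(\Sigma)\to L^8(\p\Sigma)$ gives $|d_\delta(w)|\le C\delta^{-1/4}\|w\|$. Also $d_\delta(e)\to e(p)-e(q)$ uniformly on the unit sphere of $E$. So for $\phi\in H^1(\Sigma_\delta)$ with $\phi|_\Sigma=e+w\in H$, we have
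\begin{align*}
\cE_{\Sigma_\delta}(\phi)-\int_{\p\Sigma}\rho_\delta\phi^2
&\ge c\|w\|^2+\delta N(e+w)-C\delta^2\|e+w\|^2\\
&\qquad+\delta\,d_\delta(e)^2-2\delta\,d_\delta(w)^2\\
&\ge(c-o(1))\big(\|w\|^2+\delta\|e\|^2\big)-C\delta\|e\|\|w\|
\end{align*}
as $\delta\to0$, where we used Lemma \ref{lem-HB} and decreased $c$ if necessary. Hence for small $\delta$,
\begin{equation}\label{eq-gain}
\cE_{\Sigma_\delta}(\phi)\ge(1+2c_1\delta)\int_{\p\Sigma}\rho_\delta\phi^2
\end{equation}
on a closed subspace of $H^1(\Sigma_\delta)$ which has codimension at most $k$ and contains no nonzero constant.

Let $0\le\chi\le1$ be a smooth function on $\p\Sigma$ which vanishes on the intervals $|x|\le3\delta^2$ and equals $1$ outside the intervals $|x|\le4\delta^2$. Let $ds_0$ be any smooth length element on $\p\Sigma_\delta$. For $\eta>0$, choose a conformal metric $g^*$ on $\Sigma_\delta$ with boundary length element $\chi\rho_\delta\,ds+\eta\,ds_0$. On the above subspace, $\int\phi^2ds_0$ is bounded by a multiple of $\cE_{\Sigma_\delta}(\phi)$. So if $\eta$ is small enough, depending on $\delta$, then \eqref{eq-gain} and the min-max principle give $\sigma_k(g^*)\ge1+c_1\delta$. Therefore
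$$\ts_k(g^*)\ge(1+c_1\delta)\big(L_g(\p\Sigma)-C\delta^2\big)>L_g(\p\Sigma)=\ts_k(g)$$
for small $\delta$.
\end{proof}

\section{Metrics attaining the maximal value}\label{sec-exist}

For orientable surfaces, Theorem \ref{thm-exist} now follows by induction from Theorem \ref{thm-band} and the criterion \eqref{gap1}--\eqref{gap2}. To cover nonorientable surfaces too, we include a short proof of such a criterion; compare \cite{FS16,P19,Med}. We use the following result of Petrides \cite{P19}, of which other proofs are given in \cite{KKMS,V}.

\begin{thm}[Petrides]\label{thm-P}
If the supremum of $\ts_1$ over a conformal class on a compact connected surface with boundary is greater than $2\pi$, then it is attained by a smooth metric in that class.
\end{thm}

For a finite measure $\mu$ on $\p\Sigma$, put $\Var_\mu\phi=\inf_{c\in\R}\int(\phi-c)^2d\mu$. If $\mu$ is the boundary length measure of $g$, then $\sigma_1(g)=\inf\cE(\phi)/\Var_\mu\phi$.

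\begin{lem}\label{lem-smooth}
Fix a conformal structure on $\Sigma$ and a probability measure $\mu$ on $\p\Sigma$ without atoms. If $\Lambda>0$ and $\Lambda\Var_\mu\phi\le\cE(\phi)$ for all smooth $\phi$, then $\Lambda\le M_1(\Sigma)$.
\end{lem}

\begin{proof}
Fix a metric in the class. Let $F_t$ be the flow of a vector field on $\Sigma$ which restricts to a unit tangent field of $\p\Sigma$. Let $\theta_\eta(t)=\eta^{-1}\theta(t/\eta)$, where $\theta$ is a smooth probability density supported in $[-1,1]$. Put
$$\mu_\eta=\int(F_t)_*\mu\ \theta_\eta(t)\,dt,\qquad\phi_\eta=\int\phi\circ F_t\ \theta_\eta(t)\,dt.$$
Then $\mu_\eta$ is a probability measure with smooth density, $\cE(\phi_\eta)\le(1+C\eta)\cE(\phi)$, and
$$\Var_{\mu_\eta}\phi=\Var_\mu\phi_\eta+\iint\big(\phi(F_tx)-\phi_\eta(x)\big)^2\theta_\eta(t)\,dt\,d\mu(x).$$
By the scale invariant trace and Poincar\'e inequalities, the inner integral is at most $C\int_{B(x,2\eta)}|\nabla\phi|^2$. So the last term is at most $C\sup_x\mu(B(x,2\eta))\,\cE(\phi)$. Since $\mu$ has no atoms, we get $\Var_{\mu_\eta}\phi\le(\Lambda^{-1}+o(1))\cE(\phi)$ as $\eta\to0$, uniformly in $\phi$. This remains true if a sufficiently small positive constant, depending on $\eta$, is added to the density of $\mu_\eta$. The resulting measures are the boundary length measures of conformal metrics $g_\eta$, and $\liminf\ts_1(g_\eta)\ge\Lambda$.
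\end{proof}

Write $\Sigma_0\prec\Sigma$ if $\Sigma_0$ is connected and $\Sigma$ is obtained from it by attaching one or more bands in succession. If $\Sigma$ is not a disk, then the disk is such a $\Sigma_0$.

\begin{lem}\label{lem-compact}
Suppose that $\Sigma$ is not a disk and that $M_1(\Sigma_0)<M_1(\Sigma)$ for all $\Sigma_0\prec\Sigma$. Then $M_1(\Sigma)$ is attained by a smooth metric.
\end{lem}

\begin{proof}
Let $\Lambda=M_1(\Sigma)$, so that $\Lambda>2\pi$. Take metrics $g_n$ whose boundary length measures $\mu_n$ have mass one, with $\sigma_1(g_n)\to\Lambda$. Let $h_n$ be the metric conformal to $g_n$ with geodesic boundary which has curvature $-1$ if $\chi(\Sigma)<0$, and is flat with unit area if $\chi(\Sigma)=0$.

Suppose that the injectivity radii of the doubles of $(\Sigma,h_n)$ stay away from zero. By Mumford's compactness theorem, a subsequence of $h_n$ converges smoothly, up to diffeomorphisms, to a metric $h$. The supremum of $\ts_1$ over the class of $h$ is then $\Lambda$, and Theorem \ref{thm-P} applies. So we assume that the injectivity radii tend to zero, and derive a contradiction.

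\emph{Claim.} Let $0\le\zeta_n\le1$ be Lipschitz functions with $\cE_{g_n}(\zeta_n)\to0$. Suppose that $\zeta_n$ is supported in an open set $D_n\subset\Sigma$ which has a conformal embedding $\iota_n$ into the closed unit disk, taking $D_n\cap\p\Sigma$ into the unit circle. Then $\int\zeta_n\,d\mu_n\to0$.

If not, then $\int\zeta_n\,d\mu_n\to\alpha>0$ along a subsequence. Note that $\Var_{\mu_n}\zeta_n\to0$. So after replacing $\zeta_n$ by $\min(1,2\zeta_n/\alpha)$, we have $\mu_n\{\zeta_n=1\}\to1$. As in Weinstock's argument \cite{W}, compose $\iota_n$ with an automorphism of the disk so that $\int\zeta_n\iota_n\,d\mu_n=0$. Since $\cE(\iota_n)\le2\pi$,
$$\sigma_1(g_n)\int\zeta_n^2\,d\mu_n\le\cE(\zeta_n\iota_n)\le2\pi+o(1).$$
This contradicts $\Lambda>2\pi$, and proves the claim.

If $\chi(\Sigma)=0$, then $h_n$ is a flat annulus or M\"obius band. Along a subsequence, the ratio of its width to its boundary length tends to $\infty$ or to $0$. In the first case each boundary component has a neighborhood which is a long cylinder. In the second case $\Sigma$ is covered by two long rectangles with long overlaps. In both cases, linear cutoffs give at most two sequences as in the claim whose sum is $1$ on $\p\Sigma$. This is impossible.

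Let $\chi(\Sigma)<0$. We apply the standard description of degenerating hyperbolic metrics \cite{Buser,Hummel} to the doubles; see also \cite{P19,Med}. Along a subsequence, there is a nonempty finite family of disjoint simple geodesics whose lengths tend to zero. Each is a closed interior geodesic, a boundary component, or an arc meeting $\p\Sigma$ orthogonally at its ends. Their complement converges smoothly on compact sets to $\Sigma_\infty\setminus P$, where $\Sigma_\infty$ is a compact, possibly disconnected surface with a conformal structure, and $P$ is finite. Topologically, $\Sigma_\infty$ is obtained by cutting along the geodesics and collapsing each resulting copy of them to a point. The part of $\Sigma$ which leaves all compact sets lies deep inside the collars of the geodesics. The collars which meet $\p\Sigma$ are conformally long rectangles with their long sides on $\p\Sigma$, or long cylinders with one end on $\p\Sigma$.

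Every component $\Sigma_0$ of $\Sigma_\infty$ with nonempty boundary satisfies $\Sigma_0\prec\Sigma$. To see this, make the cuts one at a time. Cutting along a nonseparating arc, collapsing a boundary component, or removing a cross cap is undone by one band. Removing a handle is undone by two bands. A cut along a separating arc or curve is undone by a boundary connected sum with the other side, which is a disk with bands attached. The first cut requires at least one band, since a geodesic as above does not cut off a disk.

Apply the claim to linear cutoffs in the collars and to logarithmic cutoffs around points of $\p\Sigma_\infty\setminus P$. The first shows that no mass escapes into the collars, and the second that no mass concentrates at a point. So a subsequence of $\mu_n$ converges to a probability measure $\mu$ on $\p\Sigma_\infty\setminus P$ without atoms. Passing to the limit, we get
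$$\Lambda\Var_\mu\phi\le\cE(\phi)$$
for all smooth $\phi$ on $\Sigma_\infty$ which vanish near $P$. Since $P$ has zero capacity, this holds for all smooth $\phi$. Taking $\phi$ locally constant shows that $\mu$ is carried by one component $\Sigma_0$. Now Lemma \ref{lem-smooth} gives $\Lambda\le M_1(\Sigma_0)$, which contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
We use induction on $1-\chi(\Sigma)$. For the disk, the result is Weinstock's theorem. Let $\Sigma$ be another surface, and let $\Sigma_0\prec\Sigma$. There are surfaces $\Sigma_0,\Sigma_1,\dots,\Sigma_l=\Sigma$, each obtained from the previous one by attaching a band. For $j<l$ we have $\chi(\Sigma_j)>\chi(\Sigma)$, so $M_1(\Sigma_j)$ is attained by the induction hypothesis. Theorem \ref{thm-band} then gives $M_1(\Sigma_j)<M_1(\Sigma_{j+1})$. Hence $M_1(\Sigma_0)<M_1(\Sigma)$, and Lemma \ref{lem-compact} completes the proof.
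\end{proof}

\end{document}
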